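\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\del}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\bar{\mathcal{S}}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{hyp}{Hypothesis}[section]
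\numberwithin{equation}{section}

\title[Diffusion of long waves]{On diffusion of long waves in a strongly disordered lattice at all polynomial times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Green's function of a divergence form difference operator with independent random conductances on $\Z^d$, $d\ge2$, at small energies inside the spectrum. The conductances are Lipschitz functions of Gaussian variables, and the ellipticity contrast is arbitrary. We prove that a wave of length $1/\ve$ obeys a linear Boltzmann equation at times of order $\ve^{-d-1}$, and that it then diffuses up to time $\ve^{-m}$, for every $m$. The diffusion constant is computed from the mean and variance of the effective conductivity. We also prove that the localization length of any low energy eigenfunction exceeds every power of its wavelength. The proof reveals the environment gradually, and controls the Dirichlet form of the squared Green's function by a matrix martingale inequality.
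\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $d\ge2$ and let $g_e$ be independent standard Gaussian variables indexed by the edges $e=(x,j)$ of $\Z^d$, where $e$ joins $x_e=x$ to $x+\mathbf e_j$. We write $\langle\cdot\rangle$ for expectation. Fix $0<\la<1$ and a nondecreasing, nonconstant Lipschitz function $\mathfrak a:\R\to[\la,1]$. We consider the operator
\be\label{A1}
H=\na^*\mathbf a\na,\qquad (f,Hf)=\sum_e a_e|\na_ef|^2,\qquad a_e=\mathfrak a(g_e),
\ee
on $\ell_2(\Z^d)$, where $\na_ef=f(x+\mathbf e_j)-f(x)$. Every law for $a_e$ which has a density bounded below on $[\la,1]$ arises in this way. The contrast $1/\la$ may be as large as we please.

Below the spectrum, the Green's function of $H$ is governed at large distances by homogenization. Its average was estimated by Conlon and Naddaf \cite{cn} and Conlon and Spencer \cite{cs}, and with much greater precision at small contrast by Bourgain \cite{b} and Kim and Lemm \cite{kl}. Recently Conlon and Dabkowski \cite{cd} used Bourgain's method and a martingale covariance formula to obtain second derivative estimates at any contrast.

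Here we let the spectral parameter approach the spectrum. Equivalently, we study the wave equation $\pa_t^2u+Hu=0$ at large times. The function $\psi_t=\sqrt Hu+i\pa_tu$ describes the distribution of energy, and we take it to be a packet of long waves:
\be\label{B1}
\psi_t=e^{-it\sqrt H}\psi_0,\quad \psi_0(x)=\ve^{d/2}\varphi(\ve x),\quad \hat\varphi\in C_c^\infty(\R^d\setminus\{0\}),\quad\|\varphi\|_2=1 .
\ee
For operators on $\R^d$, homogenization has been shown to describe such waves up to times close to $\ve^{-1-d/2}$ \cite{bg,dgr,dg}, during which the motion is ballistic. Duerinckx and Gloria \cite{dg} deduced that an eigenfunction of small energy $E$ has width at least $E^{-(d+2)/4+o(1)}$. They point out that diffusive transport of low energy waves has not been established in any form, and state it as an open problem. The physical prediction \cite{jss} is that Rayleigh scattering, which has rate of order $\ve^{d+1}$, leads to diffusion. This should persist for ever if $d\ge3$, and for an exponentially long time if $d=2$. We prove the prediction for (\ref{A1}) on every polynomial time scale.

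Let $\mathbf a_l$ be the effective conductivity matrix of the environment obtained by repeating periodically the conductances in a cube of side $l$. It is known \cite{gno,dgo} that the limits
\be\label{C1}
a_{\rm hom}I_d=\lim_{l\to\infty}\langle\mathbf a_l\rangle,\qquad Q(p,p')=\lim_{l\to\infty}l^d\,{\rm var}[\,p\cdot\mathbf a_lp'\,]
\ee
exist. We shall see that $q=\sum_jQ(\mathbf e_1,\mathbf e_j)$ is positive, and we set
\be\label{D1}
\varkappa=\frac{\pi|S^{d-1}|\,q}{2d(2\pi)^da_{\rm hom}^{3/2}},\qquad \mathbf D(p)=\frac{a_{\rm hom}}{d\varkappa|p|^{d+1}}\ .
\ee

\begin{theorem}\label{T1}
Let $m>0$ be arbitrary and $t=T\ve^{-d-1}$, where $T=T(\ve)\le\ve^{-m}$ and $T\to\infty$ as $\ve\to0$. Then for every $k\in\R^d$,
\be\label{E1}
\sum_{x\in\Z^d}|\psi_t(x)|^2\exp\Big[\frac{i\ve^{d+1}k\cdot x}{\sqrt T}\Big]\ \longrightarrow\ \int_{\R^d}|\hat\varphi(p)|^2e^{-\mathbf D(p)|k|^2}\frac{dp}{(2\pi)^d}
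\ee
in probability as $\ve\to0$.
\end{theorem}
Thus the energy at each frequency spreads according to a heat equation. No average over time or over the environment is taken in (\ref{E1}). The same estimates replace the exponent $(d+2)/4$ above by an arbitrary one.

\begin{theorem}\label{T2}
Let $m>0$. With probability one there is $E_0>0$ such that, whenever $H\psi=E\psi$ with $\|\psi\|_2=1$ and $0<E\le E_0$,
\be\label{F1}
|\psi(x)|\le E^m\qquad\text{for all }|x|\le E^{-m}.
\ee
\end{theorem}

We also identify the crossover from ballistic motion to diffusion. Let $(\mathbf x_t,\mathbf p_t)$ be the following Markov process, with expectation $\mathbb E$. Initially $\mathbf x_0=0$ and $\mathbf p_0$ has density $|\hat\varphi|^2/(2\pi)^d$. While $\mathbf p_t=p$, the position moves with velocity $\sqrt{a_{\rm hom}}\,p/|p|$. At rate $\varkappa|p|^{d+1}$ the momentum jumps to a point $p'$ of the sphere $|p'|=|p|$, chosen with density proportional to $Q(p,p')$.

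\begin{theorem}\label{T3}
Let $t\ge0$, $k\in\R^d$, and let $\mathsf F$ be constant or in $C_c^\infty(\R^d)$. Then with $t'=t\ve^{-d-1}$,
\be\label{G1}
\big(\psi_{t'},\ e^{i\ve^{d+1}k\cdot x}\,\mathsf F(-i\pa/\ve)\,\psi_{t'}\big)\ \longrightarrow\ \mathbb E\big[e^{ik\cdot\mathbf x_t}\mathsf F(\mathbf p_t)\big]
\ee
in probability as $\ve\to0$.
\end{theorem}

For \emph{weak} disorder, transport equations of this kind were derived formally in \cite{rpk}. They were proved by Erd\H{o}s and Yau \cite{ey} for the Schr\"odinger equation and by Lukkarinen and Spohn \cite{ls} for a harmonic crystal. For the weakly disordered Anderson model, Erd\H{o}s, Salmhofer and Yau \cite{esy} and Black, Drogin and Hern\'andez \cite{bdh} proved diffusion up to times which exceed the kinetic time by a fixed power of the coupling. The recent preprints \cite{o1,o2} address the spectral type of that model, and are not used here. We make no claim about the spectral type of $H$. Our proof also does not cover conductances taking finitely many values, or the non-diagonal and correlated environments of \cite{cd}.

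\subsection*{Notation}
\begin{itemize}
\item Inner products $(\cdot,\cdot)$ are linear in the second argument, and $[\cdot,\cdot]$ is a commutator. A Fourier multiplier is denoted by its symbol. The norm $\|\cdot\|$ is the operator norm. For a vector or matrix, $\|\cdot\|_s$ is the $\ell_s$ norm of its entries.
\item The proofs have a large parameter $n$ and a small exponent $\kappa>0$, which is fixed last. We set $r=n^\kappa$ and $\rho=n^{-1/100}$. Constants $C,c>0$ do not depend on $n$.
\item A quantity is \emph{negligible} if it is smaller than every power of $1/n$. We write $U\prec V$, or $U=O(V)$, if for large $n$ the norm of $U$ is at most $n^{C\kappa}V$ outside an event of negligible probability. Here $C$ depends only on $d$, and the bound on the probability is uniform in all indices.
\item All our variables are bounded by powers of $n$, at least in every moment. Hence $\prec$ is preserved by maxima over polynomially many indices and by integration over parameters. By Doob's inequality it is also preserved by conditional expectation, uniformly along a filtration.
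\end{itemize}

\section{Tools for proofs}
In \S3 we eliminate the short waves. This leaves a matrix $\bH$ on a lattice whose spacing $n$ is comparable to the wavelength, and homogenization shows that its random part is small. The Clark--Ocone formula, which takes the place of the covariance formula of \cite{cd}, writes $\bH$ as the final value of a matrix martingale. We approximate the quadratic variation of this martingale but keep the martingale itself, since an error of polynomial size in $\bH$ would be felt at some polynomial time.

In \S4 and \S5 we follow the Green's function $G$ along the martingale, while the spectral parameter moves towards the real axis. This method of characteristics comes from random matrix theory \cite{sw}. It was applied to band matrices by Yau and Yin \cite{yy}; see also \cite{dyyy,ly}. The use of $\ell_4$ norms of $G$ to control its fluctuations is taken from \cite{bdh}.

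Two instabilities have to be overcome. First, the kernel $|G(x,y)|^2$ satisfies a Riccati equation which amplifies errors at long wavelengths. We therefore follow its Dirichlet form, and show that the \emph{relative} error in this form is a small matrix martingale. This is where $d\ge2$ enters, through the sum of $|k|^{-2}$. Second, the equation for $G$ is stable in $\ell_2$, whereas we need stability in $\ell_\infty$. Since the volume is polynomial in $n$, interpolation closes this gap.

We use two probabilistic inequalities. The second inequality in (\ref{A2}) is the Gaussian form of a lemma of Marahrens and Otto \cite{mo}.

\begin{lem}\label{gauss}
Let $\zeta$ be a Lipschitz function of finitely many of the $g_e$, with gradient $\pa\zeta$. For $2<s<\infty$ and $\beta>0$ one has, in the norms of $L^s(\Omega)$,
\be\label{A2}
\|\zeta-\langle\zeta\rangle\|_s\le C_s\||\pa\zeta|\|_s,\qquad\|\zeta\|_s\le C_{s,\beta}\|\zeta\|_2+\beta\||\pa\zeta|\|_s .
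\ee
\end{lem}
\begin{proof}
For the Ornstein--Uhlenbeck semigroup $U_t$, Pisier's rotation argument gives $\|\zeta-U_t\zeta\|_s\le C_s\min(1,\sqrt t)\||\pa\zeta|\|_s$. The first inequality is the case $t=\infty$. For the second take $t$ small. By hypercontractivity and H\"older's inequality, $\|U_t\zeta\|_s\le\|\zeta\|_{s'}\le\frac12\|\zeta\|_s+C\|\zeta\|_2$ for some $s'<s$.
\end{proof}

The next lemma is a continuous time form of the matrix martingale inequality of \cite{t}.

\begin{lem}\label{mart}
Let $M_u=\sum_e\int_0^um_e\,dB_e$ for $u\le C\log n$, where the $B_e$ are independent Brownian motions and the $m_e$ are adapted matrices of size at most $n^C$.

{\rm(a)} If $\sum_em_e^*m_e\le\beta^2$ and $\sum_em_em_e^*\le\beta^2$ at all times, then $\sup_u\|M_u\|\prec\beta$.

{\rm(b)} If $M$ is scalar and $\sum_e|m_e|^2\le n^C$, then for each $j$ we have $|M_u|^2\prec n^{-j}+\int_0^u\sum_e|m_e|^2$, simultaneously for all $u$.
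\end{lem}
\begin{proof}
In (a) we may pass to the Hermitian dilation. The second derivative of $\Tr\exp$ at $M$ in the direction $m$ is at most $\Tr[m^2e^M]$. So by It\^o's formula $e^{-u/2}\Tr\exp(\pm M_u/\beta)$ are supermartingales, and we apply the maximal inequality. Part (b) follows by writing the real and imaginary parts of $M$ as time changed Brownian motions.
\end{proof}

\section{Fourier space reduction to weak disorder}
Fix an integer $m\ge d$ and $E_->0$. Let $l$ be a large integer, and assume
\be\label{A3}
n=l^2,\qquad N=n^{10m},\qquad E_-\le E\le\la/40,\qquad n^{-m}\le\eta_*\le mn^{-d}.
\ee
Until \S6 the conductances in a cube of side $nN$ about the origin are repeated periodically.

We write $p=n\xi$, where $\xi\in[-\pi,\pi]^d$ is the Fourier variable. Let $0\le\chi(p)\le1$ be smooth and radial, equal to $1$ for $|p|\le1/2$ and to $0$ for $|p|\ge1$. The symbol $\mathbf d(\xi)$ of $\na$ satisfies $n|\mathbf d|\ge2|p|/\pi$, whence
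\be\label{B3}
\tfrac12\la n^2|\mathbf d|^2+\chi^2-E\ge c .
\ee
Therefore $K=(n^2H+\chi^2-E)^{-1}$ is defined, for every $p$, on functions of the form $e^{ip\cdot x/n}$ times a periodic function. For $|p|\le3$ we put
\[
v_p=Ke^{ip\cdot x/n},\qquad w_p(x)=e^{-ip\cdot x/n}v_p(x),\qquad\Psi_p(e)=ne^{-ip\cdot x_e/n}\na_ev_p .
\]
The fields $w_p,\Psi_p$ are periodic and stationary. The mean $b(p)=\langle w_p(0)\rangle$ is real and invariant under the symmetries of the cube.

\begin{lem}\label{bloch}
For every $j$ one has $|\pa_p^jb|\le C_j$ and $|\pa_p^jw_p|+|\pa_p^j\Psi_p|\le C_j(nN)^{d/2}$. Moreover
\be\label{C3}
|\Psi_p(e)|\prec1,\qquad|w_p(x)-b(p)|\prec1/n .
\ee
\end{lem}
\begin{proof}
Conjugation by $e^{ip\cdot x/n}$ turns $K$ into an operator $K_p$ on periodic functions. Let $\Gamma$ be the multiplier $(1+n^2|\mathbf d(\xi+p/n)|^2)^{1/2}$. Then $\|\Gamma K_p\Gamma\|\le C$ by (\ref{B3}), and $\|\Gamma^{-1}\pa_p^j(K_p^{-1})\Gamma^{-1}\|\le C_j$. Hence $\|\Gamma(\pa_p^jK_p)\Gamma\|\le C_j$. Applying this to the constant function, we see that $\pa_p^jw_p$ and $\pa_p^j\Psi_p$ have bounded mean square over a period. This gives the first assertion.

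For (\ref{C3}) we follow \cite{mo,bmn}, with a weighted Neumann series as in \cite{cs,cd}. Let $\mathcal T=n^2\na K\na^*$, and let $\mathcal T_0$ be the same operator for $\mathbf a=1$. Then
\[
\mathcal T=\sum_{k\ge0}[\mathcal T_0(1-\mathbf a)]^k\mathcal T_0,\qquad\|\mathcal T_0\|\,\|1-\mathbf a\|\le\frac{1-\la}{1-\la/2}<1 .
\]
Derivatives of order $j$ of the symbol of $\mathcal T_0$ are bounded by $C_j(|\xi|+1/n)^{-j}$, so its kernel on $\Z^d$ is at most $C(1+|x|)^{-d}(1+|x|/n)^{-1}$. Its kernel on a period is therefore at most $C\omega(x-y)^{-d}$, where $\omega(x)-1$ is the distance from $x$ to $0$ on the torus. For $0<\beta\le1/4$ the Schur test with the function $\omega^{-d/2}$ gives $\|\omega^\beta\mathcal T_0\omega^{-\beta}-\mathcal T_0\|\le C\beta$. Here one sums separately over the regions where $\omega(y)/\omega(x)$ is below $1/2$, in $[1/2,2]$, and above $2$. For small $\beta$ the series thus converges in the weighted norm, and $\sum_{e'}\omega(x_{e'})^{2\beta}|\mathcal T(e,e')|^2\le C$ when $x_e=0$.

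Since $|\pa\Psi_p(e)/\pa g_{e'}|\le C|\mathcal T(e,e')||\Psi_p(e')|$, it follows that
\[
|\pa\Psi_p(e)|\le C\max_{e'}\omega(x_{e'})^{-\beta}|\Psi_p(e')| .
\]
If $s\beta>d+1$, the $L^s(\Omega)$ norm of the right side is at most $C\max_{e'}\|\Psi_p(e')\|_s$. By the second inequality of (\ref{A2}) and stationarity, $\max_e\|\Psi_p(e)\|_s\le C_s\max_e\|\Psi_p(e)\|_2\le C_s$. Finally,
\[
|\pa w_p(x)|^2\le C\|\Psi_p\|_\infty^2\,n^2\|\na K\del_x\|_2^2\le C\|\Psi_p\|_\infty^2K(x,x),
\]
and $K(x,x)\le Cn^{-2}\log n$ by (\ref{B3}). Now apply the first inequality of (\ref{A2}).
\end{proof}

Divide the torus into cubes $\square$ of side $l$ with corners $x_\square$, and write $e\in\square$ if $x_e\in\square$. Let $\phi_\square$ be the $\R^d$ valued periodic corrector of mean zero for the conductances in $\square$, and put $\Phi_e=\na_e(x+\phi_\square)$ for $e\in\square$. Thus the effective conductivity of $\square$ is
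\[
\mathbf a_l=l^{-d}\sum_{e\in\square}a_e\Phi_e\Phi_e^T,\qquad\mathbf a_l\mathbf e_j=l^{-d}\sum_{x\in\square}a_{(x,j)}\Phi_{(x,j)} .
\]
By symmetry $\langle\mathbf a_l\rangle=\al I_d$, with $\la\le\al\le1$. We use the following result of \cite{gno} (see also Remark 2 of \cite{bmn}): each moment of $\Phi_e$ is bounded uniformly in $l$, and each moment of $\phi_\square(x)$ is bounded by a power of $\log l$.

\begin{lem}\label{twoscale}
One has
\be\label{D3}
l^{-d}\sum_{e\in\square}|\Psi_p(e)-ib(p)\,p\cdot\Phi_e|^2\prec1/l .
\ee
Furthermore $1/b=\al|p|^2+\chi^2-E+O(n^{-1/5})$ in $C^j(|p|\le2)$, for every $j$.
\end{lem}
\begin{proof}
Let
\[
f(x)=e^{-ip\cdot x_\square/n}v_p(x)-b(p)\{1+ip\cdot(x-x_\square+\phi_\square(x))/n\}.
\]
By (\ref{C3}) and $l^2=n$ we have $|f|\prec1/n$ at the endpoints of all $e\in\square$. Also $|Hf|\prec n^{-2}$ at interior points of $\square$, because $n^2Hv_p=e^{ip\cdot x/n}+(E-\chi^2)v_p$ and the kernel of $\chi^2$ is bounded in $\ell_1$. Summation by parts gives $\sum_{e\in\square}|\na_ef|^2\prec l^dn^{-3}+l^{d-1}n^{-2}$, which implies (\ref{D3}).

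Pairing the equation for $v_p$ with $e^{ip\cdot x/n}$, we obtain
\[
\sum_jn(e^{-ip_j/n}-1)\langle a_{(0,j)}\Psi_p(0,j)\rangle+(\chi^2-E)b=1 .
\]
By stationarity and (\ref{D3}) the expectation equals $ib\al p_j+O(n^{-1/4})$. This proves the second claim for $j=0$, with exponent $1/4$. The general case follows by interpolation with the bounds on $\pa_p^jb$.
\end{proof}

We modify $b$ for $|p|>3/2$, keeping it smooth, positive and symmetric, so that $b=1$ for $|p|\ge2$. Periodic functions with frequencies $p\in[-\pi,\pi)^d$ are identified with $\ell_2(\Z_N^d)$, where $\Z_N=\Z/N\Z$, by the isometry $f\mapsto n^{d/2}f(n\,\cdot)$. On this space we define the real symmetric matrix $\bH$ and the multiplier $h=\langle\bH\rangle$ by
\be\label{E3}
\bH=\nu\,b^{-1}(1-\chi K\chi)b^{-1},\qquad h=\nu\,\frac{1-\chi^2b}{b^2},\qquad\nu=\frac{\pi|S^{d-1}|p_0^{d-2}}{2\al(2\pi)^d}\ .
\ee
Here $p_0=\sqrt{E/\al}<1/4$, and we let $\Sp$ be the sphere $|p|=p_0$ with its uniform probability measure. By Lemma \ref{twoscale} we have $h\ge c$ for $|p|\ge1/2$, and
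\be\label{F3}
h=\nu(\al|p|^2-E)(\al|p|^2-E+1)+O(n^{-1/5})\quad\text{in }C^j(|p|\le1/2).
\ee
The constant $\nu$ is chosen so that $\pi\del(h)\,dp/(2\pi)^d$ is close to the probability measure on $\Sp$.

Write $g_e=B_e(1)$, where the $B_e$ are independent Brownian motions with filtration $\mathcal F_t$. Define
\[
\zeta_e(t)=\langle\mathfrak a'(g_e)\Phi_e\Phi_e^T\,|\,\mathcal F_t\rangle,\qquad Q_t(p,p')=l^{-d}\sum_{e\in\square}\big\langle(p\cdot\zeta_e(t)p')^2\big\rangle .
\]

\begin{proposition}\label{model}
{\rm(a)} Up to a negligible error, $\bH=h+W_1$ with $W_t=\sum_e\int_0^t\De_e\,dB_e$. The matrices $\De_e(t)$ are real, symmetric, adapted, and supported within distance $r/2$ of $x_e/n$. They satisfy
\be\label{G3}
\sup_t\|\De_e(t)\|_\infty\prec n^{-d},\qquad\sup_t\|W_t\|\prec n^{-d/2}\le1/n .
\ee

{\rm(b)} For each $t$, the coefficients of the linear map $S_t[A]=\sum_e\De_eA\De_e$ differ by $O(n^{-d-1/4})$ from those of a deterministic, translation invariant map $\bar S_t$ of range $r$. Up to a negligible error, this acts on multipliers by
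\be\label{H3}
\bar S_t[A](p)=\nu^2n^{-d}\chi(p)^2\int Q_t(p,p')\chi(p')^2A(p')\frac{dp'}{(2\pi)^d}\ .
\ee

{\rm(c)} One has $Q_t(p,p')\le C|p|^2|p'|^2$ and $Q_t(p,p)\ge c|p|^4$. Also $\sum_jQ_t(p,\mathbf e_j)=q_t|p|^2$ for a number $q_t$, and $\int_0^1Q_t(p,p')\,dt=l^d\,{\rm var}[p\cdot\mathbf a_lp']$.
\end{proposition}
\begin{proof}
Differentiating $K$ gives $\pa\bH/\pa g_e=\mathfrak a'(g_e)u_eu_e^T$, where $u_e$ is the periodization of
\[
u_e(y)=\sqrt\nu\,n^{-d/2}\int e^{ip\cdot(x_e/n-y)}\frac{\chi(p)}{b(p)}\Psi_p(e)\frac{dp}{(2\pi)^d}\ .
\]
By Lemma \ref{bloch} we have $|u_e(y)|\prec n^{-d/2}$. Integration by parts shows that $u_e(y)$ is negligible for $|y-x_e/n|>r/2$, and we discard these entries. The Clark--Ocone formula now gives the representation in (a), with $\De_e(t)=\langle\mathfrak a'(g_e)u_eu_e^T|\mathcal F_t\rangle$. Each entry of $W_t$ has quadratic variation $O(n^{-d})$, and $W_t$ has range $r$. This proves (\ref{G3}).

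For $e\in\square$ define $\tilde u_e$ and $\tilde\De_e$ in the same way, with $x_e$ in the exponential replaced by $x_\square$ and $\Psi_p(e)/b(p)$ replaced by $ip\cdot\Phi_e$. By (\ref{D3}) the mean of $|u_e(y)-\tilde u_e(y)|$ over $e\in\square$ is $O(n^{-d/2-1/4})$. So replacing $\De_e$ by $\tilde\De_e$ changes each coefficient of $S_t$ by $O(n^{-d-1/4})$. The new coefficient is a sum over $O(l^d)$ cubes of independent variables of size $O(l^dn^{-2d})$. By Rosenthal's inequality it is within $O(n^{-d}l^{-d/2})$ of its mean, which defines $\bar S_t$.

If $A$ is a multiplier, then $\tilde\De_eA\tilde\De_e$ has Fourier kernel
\[
\nu^2n^{-2d}e^{i(p''-p)\cdot x_\square/n}\chi(p)\chi(p'')\int(p\cdot\zeta_ep')(p'\cdot\zeta_ep'')\chi(p')^2A(p')\frac{dp'}{(2\pi)^d}\ .
\]
After taking the expectation, the sum over $\square$ forces $p''=p$, and (\ref{H3}) results.

The upper bound in (c) follows from the moment bound on $\Phi_e$, and the formula defining $q_t$ from cubic symmetry. The Clark--Ocone formula gives $l^d(\mathbf a_l-\al I_d)=\sum_{e\in\square}\int_0^1\zeta_e\,dB_e$, and hence the variance identity. For the lower bound let $e=(x,j)$. By the rank one perturbation formula, changing $a_e$ within $[\la,1]$ multiplies $\Phi_e$ by a number in $[\la,1/\la]$. Since $\mathfrak a'\ge0$ and $\langle p\cdot\Phi_e\rangle=p_j$, we get $\langle p\cdot\zeta_ep\rangle\ge\la^2\langle\mathfrak a'(g_e)\rangle p_j^2$. Jensen's inequality completes the proof.
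\end{proof}

From now on we omit negligible errors. In particular the kernels of smooth multipliers such as $h$ are cut off at distance $r$. This is harmless, since all resolvents that occur have norm at most a power of $n$.

\begin{lem}\label{compare}
Let $\mathcal G=\chi(n^2H-E-i\eta_*/\nu)^{-1}\chi$ and $G=(\bH-i\eta_*)^{-1}$. Then, simultaneously for all $\psi\in\ell_2(\Z_N^d)$,
\be\label{I3}
\|\mathcal G\psi-\nu Gb^{-1}\psi\|_2\prec\|\psi\|_2+n^{-1}\|Gb^{-1}\psi\|_2 .
\ee
\end{lem}
\begin{proof}
Put $K'=(K^{-1}-i\eta_*/\nu)^{-1}$. The resolvent identity gives
\be\label{J3}
1+\mathcal G=(1-\chi K'\chi)^{-1},\qquad(n^2H-E-i\eta_*/\nu)^{-1}=K'+K'\chi(1+\mathcal G)\chi K' .
\ee
The kernel of $K\chi$ on $\ell_2(\Z_N^d)$ is $n^{-d/2}\int e^{ip\cdot(x/n-y)}\chi w_p(x)\,dp/(2\pi)^d$, so Lemma \ref{bloch} and the Schur test yield $\|K\chi-b\chi\|\prec1/n$. Hence $\chi K'\chi=\chi K\chi+i\eta_*b^2\chi^2/\nu+O(\eta_*/n)$, and
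\[
1+\mathcal G=\nu b^{-1}(1+G\mathcal E)^{-1}Gb^{-1},\qquad\mathcal E=i\eta_*(1-\chi^2)+O(\eta_*/n).
\]
Now $|1-\chi^2|+|1-b^{-1}|\le C|h|$ and $h=(\bH-i\eta_*)+O(1/n)$. It follows that $\|G\mathcal E\|\prec1/n$ and $\|(1-b^{-1})Gf\|_2\prec\|f\|_2+\|Gf\|_2/n$ for all $f$. These imply (\ref{I3}).
\end{proof}

\section{Configuration space estimates along the martingale}
Let $\cB$ be the Hilbert space of complex matrices on $\Z_N^d$ which vanish for $|x-y|>r$, with norm $\|\cdot\|_2$. Let $\bd$ be the orthogonal projection onto $\cB$, and let $\mathfrak t$ denote transposition. We set
\begin{gather*}
\gamma_t=\frac{\nu^2n^{-d}q_tp_0^4}{d},\qquad\sigma(p)=\frac{|p|^2\chi(p)^2}{p_0^2},\qquad\varsigma={\rm p.v.}\int\frac{\sigma}{h}\frac{dp}{(2\pi)^d},\\
z_t=i\eta_*+(\varsigma+i)\int_t^1\gamma_s\,ds,\qquad\eta=\Im z_t,\qquad G=(h+W_t-z_t)^{-1}.
\end{gather*}
Thus $\eta$ decreases from $\eta_0\asymp n^{-d}$ to $\eta_*$, and the final value of $G$ is the matrix of Lemma \ref{compare}. The matrix $G$ is symmetric, and $P=\Im G=\eta GG^*=\eta G^*G$.

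We use $u=\log(\eta_0/\eta)$ as the time variable. It runs over an interval $[0,u_*]$ with $u_*\le C\log n$. After this deterministic time change we still write $dW=\sum_e\De_e\,dB_e$. Then
\be\label{A4}
\sum_e\De_eA\De_e=\eta\,\cS[A],\qquad\cS=S_t/\gamma_t,\qquad\sum_e|\De_e(x,y)|^2\prec\eta .
\ee
The map $\cS$ depends only on $\bd A$, is self-adjoint on $\cB$, commutes with $\mathfrak t$, and has norm $O(1)$ in every $\ell_s$. Put $\bS=\bar S_t/\gamma_t$, and let $\mathfrak e_u$ be $n^{-1/5}$ plus the largest modulus of a coefficient of $\cS-\bS$. By Proposition \ref{model},
\be\label{B4}
\int_0^{u_*}\mathfrak e_u\,du\prec n^{-1/5}.
\ee
It\^o's formula gives
\be\label{C4}
dG=-G\,dW\,G+\eta\,GDG\,du,\qquad D=\cS[G]-(\varsigma+i),\qquad\cS[P]=1+\Im D .
\ee
Our main objects are the operators on $\cB$ defined by
\be\label{D4}
X[A]=\eta\bd(GAG^*),\qquad J[A]=\eta\bd(GAG).
\ee
Note that $X^*[A]=\eta\bd(G^*AG)$, so that $X^*=\mathfrak tX\mathfrak t$.

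We shall compare $X$ with the resolvent of a Boltzmann operator. Let $\mathcal P_u$ be the symmetric Markov operator on $L^2(\Sp)$ with kernel $d\,Q_t(p,p')/(q_tp_0^4)$. For a wave vector $k$ let $w(p)=\nu\al\,k\cdot p/\eta_0$, and put
\be\label{E4}
\sX_u(k)=e^{-u}\big(e^{-u}+iw+\mathcal C_u\big)^{-1},\qquad\mathcal C_u=\int_0^ue^{-s}(1-\mathcal P_s)\,ds .
\ee
Then $\|\sX\|\le1$ and $d\sX/du=-\sX+\sX\mathcal P\sX$.

A matrix $A\in\cB$ has symbol $\sum_yA(x,y)e^{ip\cdot(y-x)}$. Let $\sR A\in\ell_2(\Z_N^d)\otimes L^2(\Sp)$ be obtained by restricting the symbol to $p\in\Sp$, and keeping only its Fourier modes in $x$ with $|k|\le\rho^{-6}\eta_0$. Clearly $\|\sR\|\prec1$. We set $\bar X=\sR^*\sX\sR$. Since $\bS$ has range $r$, it commutes with multiplication by $e^{ik\cdot x}$ up to $O(|k|)$. Hence (\ref{H3}) implies
\be\label{F4}
\sR\bS\sR^*=\mathcal P+O(\rho).
\ee
Finally, let $\bar P(x,y)$ be the mean of $e^{ip\cdot(x-y)}$ over $\Sp$.

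\begin{lem}\label{free}
At time $0$ one has $|G_0(x,y)|\prec(1+|x-y|)^{-1/2}$. The entries of $\bd(P_0-\bar P)$ and of $\bS_u[G_0]-(\varsigma+i)\sigma$ are $O(n^{-1/5})$. Moreover $\|X_0-\bar X_0\|+\|J_0\|\prec\rho$.
\end{lem}
\begin{proof}
Since $N\ge\eta_0^{-2}$, sums over $p$ may be replaced by integrals. Near $\Sp$ we use $s=h(p)$ and the direction of $p$ as coordinates. The level surfaces are uniformly convex by (\ref{F3}), so the Fourier transforms of their surface measures are at most $C(1+|x|)^{-(d-1)/2}$. Integration against $ds/|s-z_0|$ gives the first claim. The second follows from Plemelj's formula, (\ref{H3}) and the cubic symmetry of $h$.

On matrices $e^{ik\cdot x}A(p)$, the operators $X_0$ and $J_0$ are compressions of multiplication by $\eta_0G_0(p+k)\overline{G_0(p)}$ and $\eta_0G_0(p+k)G_0(p)$. These functions are tested against trigonometric polynomials whose $C^1$ norms are $O(1)$. For $s\le s'$, uniform convexity shows that the set where $|h(p)|\le s$ and $|h(p\pm k)|\le s'$ has measure at most $Cs(s'/|k|)^{1/2}$. Summing over dyadic $s,s'\ge\eta_0$, we see that both functions have $L^1$ norm $O((\eta_0/|k|)^{1/2})$. This suffices when $|k|>\rho^{-6}\eta_0$.

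For smaller $k$, the region $|s|>\rho^{-10}\eta_0$ contributes $O(\rho^{10})$. In the remaining region $h(p+k)=s+2\eta_0w+O(\rho^{14}\eta_0)$, and the smooth factors may be replaced by their values on $\Sp$. The claim now follows from
\[
\int_\R\frac{\eta_0\,ds}{(s+2\eta_0w-z_0)(s-\bar z_0)}=\frac\pi{1+iw},\qquad\int_\R\frac{\eta_0\,ds}{(s+2\eta_0w-z_0)(s-z_0)}=0 .\qedhere
\]
\end{proof}

The next lemma is the diffusion approximation. Let $\mathbf 1$ be the constant function on $\Sp$, and define
\be\label{G4}
\La=\La_u(k)=\frac{\|w\|_2^2}{e^{-u}+\|w\|_2^2},\quad\text{so that}\quad\frac{d\La}{du}=\La(1-\La),\quad\frac1\La-1\asymp\frac{\eta\eta_0}{|k|^2}\ .
\ee

\begin{lem}\label{diff}
For $u\ge C$ and all $k$ one has $\|\sX-(1-\La)\mathbf 1\mathbf 1^*\|\le Ce^{-u/4}$. If also $|k|\le e^{-u/4}\eta_0$, then
\be\label{H4}
\|(1-\sX)\mathbf 1-\La\mathbf 1\|_2\le Ce^{-u/4}\La^{1/2},\qquad|1-(\mathbf 1,\sX\mathbf 1)-\La|\le Ce^{-u/4}\La .
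\ee
\end{lem}
\begin{proof}
Put $\vartheta=e^{-u}$ and $\varpi=|k|/\eta_0$. By Proposition \ref{model}(c) the kernel of $\mathcal P_s$ is bounded below near the diagonal of the connected set $\Sp$. Hence $\mathcal C\ge c$ on $\mathbf 1^\perp$. The kernel is also even in $p'$, so $(\vartheta+\mathcal C)w=w$.

Let $B$ be the inverse of the compression of $\vartheta+iw+\mathcal C$ to $\mathbf 1^\perp$. Then $\|B\|\le C$ and $\|Bw-w\|_2\le C\varpi^2$. The Schur complement formula gives
\[
\mathsf x=(\mathbf 1,\sX\mathbf 1)=\frac{\vartheta}{\vartheta+(w,Bw)},\qquad\sX\mathbf 1=\mathsf x(\mathbf 1-iBw),
\]
with a similar formula for $\sX^*\mathbf 1$. It also shows that the compression of $\sX$ to $\mathbf 1^\perp$ has norm at most $C(\vartheta+|\mathsf x|\varpi^2)$. If $\varpi\le\vartheta^{1/4}$ then $|\mathsf x-(1-\La)|\le C\varpi\La(1-\La)$. Since $\varpi(1-\La)\le C(\vartheta\La)^{1/2}$, all the claims follow in this case.

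Now let $\varpi\ge\vartheta^{1/4}$ and $(\vartheta+iw+\mathcal C)f=f'$. The component of $f$ in $\mathbf 1^\perp$ satisfies $\|f_\perp\|_2^2\le C\|f\|_2\|f'\|_2$. The equation gives $\|wf\|_2\le2\|f'\|_2+2\|f_\perp\|_2$, while $\|f\|_2\le C\varpi^{-1}\|wf\|_2+C\|f_\perp\|_2$. Together these yield $\|f\|_2\le C(1+\varpi^{-2})\|f'\|_2$. So $\|\sX\|$ and $1-\La$ are both at most $C\vartheta^{1/2}$.
\end{proof}

We divide the time interval at $u_0$, where
\be\label{I4}
\theta=e^{-u_0}=\rho^{1/10},\qquad\del=\theta^{1/8}.
\ee
For $u\ge u_0$ only slowly varying densities survive. Let $\cV\subset\ell_2(\Z_N^d)$ be spanned by the modes with $|k|\le\del^2\eta_0$. Define $\iota,\Pi^*:\cV\to\cB$ by letting $\iota f$ be the diagonal matrix $f$, and $\Pi^*f=\bd(f\bar P)=\sR^*(f\otimes\mathbf 1)$. Then $\Pi\iota=1$. By Lemma \ref{diff},
\be\label{J4}
\tilde X=\Pi^*(1-\La)\Pi\quad\text{satisfies}\quad\|\tilde X-\bar X\|\prec\del^2\quad\text{for }u\ge u_0 .
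\ee
For $f,f'\in\cV$ we write $F=[f,G]$ and $F'=[f',G]$. We define $Y:\cV\to\cB$ and $L=\iota^*Y$ by
\be\label{K4}
\begin{gathered}
Yf=\eta\bd(FG^*)=\bd(fP)-X\iota f,\\
(f,Lf')=\frac\eta2\Tr F^*F'=\frac\eta2\sum_{x,y}|G(x,y)|^2\,\overline{(f(x)-f(y))}\,(f'(x)-f'(y)).
\end{gathered}
\ee
Thus $L$ is the Dirichlet form of the squared Green's function. Both $Y$ and $L$ annihilate constants. We put $\hat Y=Y\La^{-1/2}$ and $\hat L=\La^{-1/2}L\La^{-1/2}$, with the convention that $\hat Y=0$ and $\hat L=1$ on constants. By (\ref{G4}),
\be\label{L4}
\|\na f\|_2\le C\eta_0\|\La^{1/2}f\|_2,\qquad f\in\cV .
\ee

\begin{hyp}\label{boot}
At time $u$ the following inequalities hold:
\begin{enumerate}
\item[(i)] $\|G-G_0\|_\infty\le\rho$ and $\|J\|\le\rho^{1/2}$;
\item[(ii)] $\|X-\bar X\|\le\rho^{1/2}$, if $u\le u_0$;
\item[(iii)] $\|X-\tilde X\|\le\del$ and $\|\hat L-1\|\le\del$, if $u\ge u_0$.
\end{enumerate}
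\end{hyp}

Let $\tau$ be the infimum of $u_*$ and the times at which Hypothesis \ref{boot} fails. We also stop if the bounds (\ref{G3}) or (\ref{B4}) are violated, which has negligible probability. From here through the proof of Proposition \ref{main}, all estimates are for $u\le\tau$.

By (i) and Lemma \ref{free},
\be\label{M4}
\eta\sum_y|G(x,y)|^2=P(x,x)\le\|G\|_\infty\prec1,\qquad|G(x,y)|\prec\rho\ \text{ if }|x-y|\ge\rho^{-2}.
\ee
The Schwarz inequality then gives, for $A\in\cB$ and any matrix $V$,
\be\label{N4}
\|AG\|_2\prec\eta^{-1/2}\|A\|_2,\qquad\|\bd(VG)\|_2\prec\eta^{-1/2}\|V\|_2 .
\ee
The same holds with $G$ on the left, or with $G^*$ or $P$ in place of $G$. In particular $\|X\|\prec1$.

By Lemma \ref{free} and the inequality $|\sigma-1|\le C|h|+O(n^{-1/5})$, we have
\be\label{O4}
D=\cS[G-G_0]+D',\qquad D'=\beta h+O(\mathfrak e),
\ee
where $\beta$ is a bounded multiplier. Using $hG=1+(z-W)G$ and $\|z-W\|\prec1/n$, we conclude that
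\be\label{P4}
\eta\|GD'G\|_\infty\prec\mathfrak e,\qquad\eta\|GDG\|_\infty+\eta\|DG\|+\eta\|GD\|\prec\rho+\mathfrak e .
\ee

We write $dZ\doteq\mathcal A\,du$ if $Z_u-Z_{u'}-\int_{u'}^u\mathcal A$ is $O(\rho)$ in operator norm, uniformly for $u'\le u\le\tau$ in the interval considered.

\begin{proposition}\label{evol}
One has
\be\label{Q4}
dX\doteq(-X+X\bS X)\,du,\qquad dJ\doteq(-J+J\bS J)\,du .
\ee
For $u\ge u_0$ one also has $\|\hat Y\|\prec1$ and
\be\label{R4}
d\hat Y\doteq\big[X\bS\hat Y-\tfrac12\hat Y(1-\La)\big]du,\qquad d\hat L\doteq\big[\tfrac12(\La\hat L+\hat L\La)-\hat Y^*\mathfrak t\bS\hat Y\big]du .
\ee
\end{proposition}
\begin{proof}
Let $A\in\cB$ satisfy $\|A\|_2\le1$, and let $f,f'\in\cV$ satisfy $\|\La^{1/2}f\|_2,\|\La^{1/2}f'\|_2\le1$. By (iii) we have $\eta\|F\|_2^2\le4$, so $\|\hat Y\|\prec1$ by (\ref{N4}). By (\ref{L4}), the commutator of $f$ with a matrix of $\cB$ having entries $O(1)$ has $\ell_2$ norm $O(\eta_0)$. Similarly $\sum_e\|[f,\De_e]\|_2^2\prec\eta\eta_0^2$. Write $C_f=[h+W,f]$. Then $F=GC_fG$, and so $Fh=GC_f+F(z-W)$, with a similar formula for $hF$. With (\ref{N4})--(\ref{P4}) this gives
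\be\label{S4}
\|F\,\Im D\|_2+\|(\Im D)F\|_2+\eta\|[f,GDG]\|_2\prec(\rho+\mathfrak e)\eta^{-1/2}.
\ee

\emph{Drift terms.} By (\ref{B4}) we may ignore a drift which is $O(\rho+\mathfrak e)$, and in particular may replace $\cS$ by $\bS$. By (\ref{N4}), (\ref{P4}) and (\ref{S4}), the term $\eta GDG$ of (\ref{C4}) contributes such a drift to each of $X[A]$, $J[A]$, $Yf$ and $(f,Lf')$. The factor $\eta$ in the definitions contributes $-X$, $-J$, $-Y$ and $-L$. It remains to find the It\^o corrections. For $X$ and $J$ these are $X\cS X$ and $J\cS J$, by (\ref{A4}). For $Y$ and $L$ we use
\be\label{T4}
[f,G\De_eG]=F\De_eG+G\De_eF+G[f,\De_e]G .
\ee

The correction for $Yf$ is $\eta\sum_e\bd([f,G\De_eG]G^*\De_eG^*)$, which equals
\[
\eta\bd(F\cS[P]G^*)+X\cS Yf+X\Big[\eta^{-1}\sum_e[f,\De_e]P\De_e\Big].
\]
The first term is $Yf+O(\rho+\mathfrak e)$ by (\ref{C4}) and (\ref{S4}), and the last is $O(\eta_0)$. So the drift of $Y$ is $X\cS Y$.

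The correction for $(f,Lf')$ is $\frac\eta2\sum_e\Tr[f,G\De_eG]^*[f',G\De_eG]$. Pairing the first term of (\ref{T4}) with itself gives
\[
\tfrac\eta2\Tr(F^*F'\cS[P])=(f,Lf')+O(\rho+\mathfrak e),
\]
and the second term paired with itself has the same value. The third term can be dropped, by the Schwarz inequality and the bound $\eta\sum_e\|G[f,\De_e]G\|_2^2\prec\eta_0^2$. The two cross terms add up to
\[
\tfrac{\eta^2}2\big\{(G^*F,\cS[F'G^*])+(FG^*,\cS[G^*F'])\big\}=-(Yf,\mathfrak t\cS Yf'),
\]
because $\mathfrak t(FG^*)=-G^*F$. So the drift of $L$ is $L-Y^*\mathfrak t\cS Y$. Differentiating the weights $\La^{-1/2}$ by means of (\ref{G4}), we obtain the drifts in (\ref{R4}).

\emph{Martingale terms.} For $U\in\cB$ let $\mathcal N(U)=\|U\|_2^2+\eta\eta_0\|U\|_1^2$. Since $d\ge2$ we have $N^{-d}\sum_{k\ne0}|k|^{-2}\le C\log N$. Hence by (\ref{G4}), with the constant mode omitted,
\be\label{U4}
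\|\La^{-1/2}\iota^*U\|_2^2\prec\mathcal N(U).
\ee
Let $R=2\rho^{-2}$, and let $G^\#$ stand for any of $G,G^*,P$. Call a matrix $V$ \emph{admissible} if
\[
\eta\|V\|_2^2\prec1,\qquad\sum_{|x-y|\le R}|V(x,y)|^2\prec R^{d+2}.
\]
By (\ref{L4})--(\ref{N4}) the matrices $AG^\#$, $G^\#A$ and $F$ are admissible. If $V$ is admissible then so is $\eta VG^\#$, since $\eta\|G^\#\|\le1$ and $|\eta VG^\#(x,y)|^2\prec\eta\sum_{y'}|V(x,y')|^2$. We claim that for admissible $V$,
\be\label{V4}
\sum_e\mathcal N(\bd(V\De_eG^\#))+\sum_e\mathcal N(\bd(G^\#\De_eV))\prec\rho^2 .
\ee
By transposition it is enough to treat the first sum. From (\ref{A4}) and (\ref{M4}), separating the terms with $|x-x'|>R$ from the others, we have
\begin{align*}
\sum_e\|\bd(V\De_eG^\#)\|_2^2&\prec\eta\sum_{|x-y|\le r}\ \sum_{|x'-y'|\le r}|V(x,x')|^2|G^\#(y',y)|^2\\
&\prec\rho^2\eta\|V\|_2^2+\eta R^{d+2}\prec\rho^2 .
\end{align*}
Also $\sum_{|x-y|\le r}|V(x,x')||G^\#(y',y)|\prec\eta^{-1/2}\|V\del_{x'}\|_2$, whence
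\[
\eta\eta_0\sum_e\|\bd(V\De_eG^\#)\|_1^2\prec\eta\eta_0\|V\|_2^2\prec\eta_0 .
\]
This proves (\ref{V4}). By (\ref{M4}) we also have $\mathcal N(\bd(G\del_{x'}\del_{y'}^TP))\prec1/\eta$, and therefore
\be\label{W4}
\sum_e\mathcal N(\bd(G[f,\De_e]P))\prec\eta_0^2 .
\ee

Let $\pa_e$ denote the coefficient of $dB_e$. Each of $\pa_eX[A]$, $\pa_eX^*[A]$, $\pa_eJ[A]$, $\pa_eJ^*[A]$ and $\pa_e\bd(AP)$ is a combination of two terms of the form occurring in (\ref{V4}). For example, $\pa_eX[A]=-\bd(G\De_eV+V\De_eG^*)$ with $V=\eta GAG^*$. With $V=\eta FG^*$ we have in the same way
\[
\pa_eYf=-\bd\big(F\De_eP+G\De_eV+V\De_eG^*+G[f,\De_e]P\big).
\]
Finally, (\ref{K4}) shows that $L^*=L=\iota^*Y$ and $Y^*A=\iota^*\bd(AP)-\iota^*X^*[A]$. So by (\ref{U4})--(\ref{W4}) the martingale parts of $X$, $J$, $\hat Y$ and $\hat L$ satisfy both conditions of Lemma \ref{mart}(a), with $\beta=O(\rho)$.
\end{proof}

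\section{Stability of the evolution}
We show that the inequalities of Hypothesis \ref{boot} improve themselves. We use repeatedly the following observation. Suppose that $dZ\doteq(\mathcal AZ+Z\mathcal A'+\mathcal E)\,du$, where $\|\mathcal A\|,\|\mathcal A'\|\prec1$, and that the propagator of the homogeneous equation has norm at most $\mathcal K$. Then
\be\label{A5}
\sup\|Z\|\prec\mathcal K\big(\|Z_{\rm initial}\|+\rho+\sup\|\mathcal E\|\big).
\ee
To see this, subtract the $O(\rho)$ error from $Z$ and apply Duhamel's formula, recalling that $u_*\le C\log n$.

\begin{lem}\label{local}
One has $\|J\|\prec\rho$ and $\|G-G_0\|_\infty\prec\del^{1/2}\rho$.
\end{lem}
\begin{proof}
The first bound follows from (\ref{Q4}), (\ref{A5}) and Lemma \ref{free}, since $\|J\bS J\|\prec\rho$.

For the second write $G=G_0-M+M'$, with $M=\int G\,dW\,G$ and $M'=\int\eta GDG\,du$. Define
\[
\mu=\max_y\Big\{\eta\sum_x|G(x,y)|^4\Big\}^{1/2},\qquad U_y=\bd(G\del_y\del_y^TG^*).
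\]
By (\ref{M4}) we have $\mu\prec\rho$, $\|U_y\|_2\prec\rho\eta^{-1/2}$ and $\|U_y\|_1\prec1/\eta$. The rate of quadratic variation of $M(x,y)$ is
\be\label{B5}
\sum_e|G\De_eG(x,y)|^2=X\cS[U_y](x,x)\prec\mu^2 .
\ee

We now improve the bound on $\mu$. As maps from $\ell_1$ to $\ell_2$, the translation invariant operators $\bar X$ and $\tilde X$ have squared norms $O((\rho^{-6}\eta_0)^d)$ and $O(N^{-d}\sum_k(1-\La))=O(\eta\eta_0)$ respectively. The first is $O(\eta\rho^4)$ for $u\le u_0$, and the second is $O(\eta\rho^4)$ for all $u$. Hence (ii) and (iii) of Hypothesis \ref{boot} give $\eta^{1/2}\|X\cS[U_y]\|_2\prec\del\rho+\rho^2$. We apply Lemma \ref{mart}(b) to each $M(x,y)$, and then Minkowski's inequality in $x$. Since $\eta$ is decreasing, this yields
\[
\eta^{1/2}\|M\del_y\|_4^2\prec\del\rho .
\]
By (\ref{P4}), the vector $\eta GDG\del_y$ has $\ell_\infty$ norm $O(\rho+\mathfrak e)$ and $\ell_2$ norm $O((\rho+\mathfrak e)\eta^{-1/2})$. So $\eta^{1/2}\|M'\del_y\|_4^2\prec\rho^2$. The same bound holds for $G_0$, as one sees from Lemma \ref{free} on splitting the sum at $|x-y|=\rho^{-4}$. We conclude that $\mu\prec\del\rho$. By (\ref{B5}) it follows that $\|M\|_\infty\prec\del\rho$.

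Let $Z=\bd(G-G_0)$. From (\ref{O4}) and (\ref{P4}) we now have, entry by entry,
\be\label{C5}
G_u-G_0=\int_0^u\eta\,G\cS[Z]G\,ds+O(\del\rho),\qquad Z_u=\int_0^uJ\cS[Z]\,ds+O(\del\rho).
\ee
Choose $a\ge2$, depending only on $d$ and $m$, so that $N^{2d/a}\le\del^{-1/2}$. On $\ell_2$ the operator $J\cS$ has norm $O(\rho)$. On $\ell_\infty$ it has norm $O(1)$, by (\ref{M4}). By the Riesz--Thorin theorem its norm on $\ell_a$ is $O(\rho^{2/a})$, which is less than $1/(2u_*)$ if $\kappa$ is small enough. The second equation of (\ref{C5}) then gives
\[
\sup\|Z\|_\infty\le\sup\|Z\|_a\prec N^{2d/a}\del\rho\le\del^{1/2}\rho .
\]
We insert this in the first equation and use (\ref{M4}).
\end{proof}

\begin{lem}\label{early}
For $u\le u_0$ one has $\|X-\bar X\|\prec\rho^{3/5}$. If $\tau\ge u_0$, then at time $u_0$ the operators $X-\tilde X$, $\hat Y-\Pi^*\La^{1/2}$ and $\hat L-1$ are $O(\del^2)$.
\end{lem}
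\begin{proof}
By (\ref{F4}) and (\ref{Q4}), the difference $Z=X-\bar X$ satisfies
\[
dZ\doteq(-Z+\bar X\bS Z+Z\bS\bar X+Z\bS Z)\,du ,
\]
and the last term is $O(\rho)$ by (ii). Since $\|\sX\|\le1$ and $\|\sR\bS\sR^*\|\le2$, a product of $j$ factors $\bar X\bS$ has norm at most $n^{C\kappa}2^j$. The same holds for $\bS\bar X$. The Dyson series shows that (\ref{A5}) holds with $\mathcal K=O(e^{4u_0})=O(\rho^{-2/5})$, which proves the first claim.

The bound on $X-\tilde X$ follows from (\ref{J4}). From $F=GC_fG$ we have the identities
\[
Yf=\frac1{2i\eta}(J-X)[C_f],\qquad(f,Lf')=\frac1{8\eta^2}\big(C_f,(X+X^*-J-J^*)[C_{f'}]\big).
\]
Here $\|C_f\|_2\prec\|\na f\|_2$. By (\ref{F3}) and (\ref{G3}) we also have $\sR C_f=2\eta_0wf+O(n^{-1/5}\|\na f\|_2)$. At time $u_0$ we have $\eta=\theta\eta_0$, and (\ref{E4}) gives
\[
\sX(iw/\theta)=(1-\sX)\mathbf 1,\qquad(w/\theta,\sX w/\theta)=1-(\mathbf 1,\sX\mathbf 1).
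\]
Using (\ref{L4}), we find that up to errors $O(\rho^{3/5}\theta^{-2})$,
\[
\hat Yf=\sR^*(1-\sX)(\La^{-1/2}f\otimes\mathbf 1),\qquad\hat L=\La^{-1}\{1-\Re(\mathbf 1,\sX\mathbf 1)\}
\]
on the nonconstant modes. Now apply (\ref{H4}).
\end{proof}

\begin{lem}\label{late}
For $u\ge u_0$ one has $\|X-\tilde X\|+\|\hat L-1\|\prec\del^2$.
\end{lem}
\begin{proof}
Define $\jmath:\cV\to\cB$ by letting $\jmath f$ be the matrix with symbol $f(x)\sigma(p)$. Then $\Pi\jmath=1$. As in (\ref{F4}) we have $\bS\Pi^*=\jmath+O(\rho)$ and $\mathfrak t\jmath=\jmath+O(\rho)$, and also $\mathfrak t\Pi^*=\Pi^*+O(\rho)$. Let $\Theta=1-\Pi^*\iota^*$, so that $\Theta\Pi^*=0$. By Lemma \ref{early}, the operators $\Theta X$ and $\Theta\hat Y$ are $O(\del^2)$ at time $u_0$. We make four estimates in turn.

First let $Z=\Theta X$. By (\ref{Q4}) and (iii),
\[
dZ\doteq Z\big[-1+\jmath(1-\La)\Pi+O(\del)\big]du .
\]
The propagator of $-1+\jmath(1-\La)\Pi$ from $u'$ to $u$ is
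\[
\jmath\exp\Big(-\int_{u'}^u\La\Big)\Pi+e^{u'-u}(1-\jmath\Pi),
\]
which is $O(1)$. Hence (\ref{A5}) gives $\sup\|Z\|\prec\del^2+\del\sup\|Z\|$, and so $\|\Theta X\|\prec\del^2$.

Second, by (\ref{R4}) we have $d(\Theta\hat Y)\doteq[-\frac12\Theta\hat Y(1-\La)+O(\del^2)]\,du$. Therefore $\|\Theta\hat Y\|\prec\del^2$, which means that
\be\label{D5}
\hat Y=\Pi^*\La^{1/2}\hat L+O(\del^2).
\ee

Third, (\ref{D5}) implies that $\hat Y^*\mathfrak t\bS\hat Y=\hat L\La\hat L+O(\del^2)$. So by (\ref{R4}) the difference $Z=\hat L-1$ satisfies
\[
dZ\doteq\big[-\tfrac12(\La Z+Z\La)-Z\La Z+O(\del^2)\big]du .
\]
The linear part generates a contraction, and $\|Z\La Z\|\le\del^2$ by (iii). Hence $\|\hat L-1\|\prec\del^2$.

Finally, (\ref{D5}) now gives $Y=\Pi^*\La+O(\del^2)$. By (\ref{K4}), (i) and Lemma \ref{free} it follows that $X\iota=\Pi^*(1-\La)+O(\del^2)$. Since $X^*\iota=\mathfrak tX\iota$, we obtain $\iota^*X=(1-\La)\Pi+O(\del^2)$. Therefore $X=\Pi^*\iota^*X+\Theta X=\tilde X+O(\del^2)$.
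\end{proof}

\begin{proposition}\label{main}
Assume {\rm(\ref{A3})}, and let $\kappa$ be sufficiently small depending on $d$ and $m$. Outside an event of negligible probability, Hypothesis \ref{boot} holds on $[0,u_*]$. In particular, for $G=(\bH-i\eta_*)^{-1}$,
\be\label{E5}
\|G\|_\infty\prec1,\qquad\|X-\sR^*\sX_{u_*}\sR\|\prec\del^2 .
\ee
\end{proposition}
\begin{proof}
Inequalities (i) and (ii) hold strictly at time $0$ by Lemma \ref{free}, and (iii) holds strictly at time $u_0$ by Lemma \ref{early}. By Lemmas \ref{local}--\ref{late}, each inequality holds up to time $\tau$ with a power of $n$ to spare. Since all the quantities are continuous in $u$, it follows that $\tau=u_*$. For (\ref{E5}) we use also (\ref{J4}).
\end{proof}

\section{Wave estimates from Green's function estimates}
We return to $\Z^d$. By the Combes--Thomas estimate, the kernel of $(n^2H-E-i\eta_*/\nu)^{-1}$ decays exponentially on the scale $n^2/\eta_*\le n^{2m}$. Its action on functions concentrated within distance $nr$ of the origin is therefore changed only negligibly by periodization.

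\begin{proof}[Proof of Theorem \ref{T2}]
Put $\eta'=\eta_*/\nu$ with $\eta_*=n^{-m}$, and let $\mathcal R=(n^2H-E-i\eta')^{-1}$. In (\ref{J3}) we have $\chi K'\del_0=\chi K\del_0+O(\eta')$. By Lemma \ref{bloch}, the vector $b^{-1}\chi K\del_0\in\ell_2(\Z_N^d)$ is bounded in norm and is negligible outside a ball of radius $r$. So (\ref{I3}), (\ref{J3}), (\ref{M4}) and (\ref{E5}) give $|\mathcal R(0,0)|\prec n^{m/2}$.

By stationarity the same bound holds for $\mathcal R(x,x)$. We may take it to hold simultaneously for all $|x|\le n^m$, and for all $E$ in a grid of spacing $n^{-m-1}$ in $[\la/160,\la/40]$. By the Borel--Cantelli lemma, with probability one this is so for all large $l$. Every small eigenvalue of $H$ is within $n^{-2}\eta'$ of $n^{-2}E$, for some $l$ and some grid point $E$. The spectral theorem then shows that its eigenfunction satisfies
\[
|\psi(x)|^2\le2\eta'\,\Im\mathcal R(x,x)\le n^{1-m/2},\qquad|x|\le n^m .
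\]
The eigenvalue is comparable to $n^{-2}$ and $m$ is arbitrary, so (\ref{F1}) follows.
\end{proof}

We prove Theorems \ref{T1} and \ref{T3} together. In the first case let $T$ be as in Theorem \ref{T1} and $\mathsf F=1$. In the second let $T=1$. Put
\[
U_t=e^{-itT\ve^{-d-1}\sqrt H},\quad\mathcal O=e^{i\ve^{d+1}T^{-1/2}k\cdot x}\mathsf F(-i\pa/\ve),\quad I_\ve(t)=(U_t\psi_0,\mathcal OU_t\psi_0).
\]
Let $I(t)$ be the right side of (\ref{E1}) with $\mathbf D$ replaced by $t\mathbf D$ in the first case, and the right side of (\ref{G1}) in the second.

\begin{lem}\label{abel}
For each $s>0$, the integral $\int_0^\infty se^{-st}I_\ve(t)\,dt$ converges in probability to $\int_0^\infty se^{-st}I(t)\,dt$ as $\ve\to0$.
\end{lem}
\begin{proof}
Choose $n=l^2$ so that $n\ve$ tends to a positive constant. We take this constant so small that $\hat\varphi(p/n\ve)$ and, unless it is constant, $\mathsf F(p/n\ve)$ are supported in $|p|^2<\la/80$. Choose $E_-$ so that $\la|p|^2>2E_-$ on the support of $\hat\varphi(p/n\ve)$. With $s'=s\ve^{d+1}/T$, Plancherel's theorem gives
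\be\label{A6}
\int_0^\infty se^{-st}I_\ve(t)\,dt=\frac{s'}{2\pi}\int_\R(f_\omega,\mathcal Of_\omega)\,d\omega,\qquad f_\omega=(\sqrt H-\omega-is'/2)^{-1}\psi_0 .
\ee
Write $n^2(\omega+is'/2)^2=E+i\eta_*/\nu$. We first keep only those $\omega>0$ for which $E\in[E_-,\la/40]$, and we replace $f_\omega$ by $\chi f_\omega$. Then (\ref{A3}) holds for a suitable $m$, and
\[
\chi f_\omega=(2\omega+is')n^2\mathcal G\psi_0+\chi(\sqrt H+\omega+is'/2)^{-1}\psi_0 .
\]
The last term is $O(n)$ and does not contribute in the limit.

We pass to the torus. In doing so we replace $n\ve^{d+1}T^{-1/2}k$ by the nearest point $k'$ of the dual lattice of $\Z_N^d$, which makes a relative error $O(n^{2m}/N)$. The observable becomes $A=e^{ik'\cdot x}\mathsf F(p/n\ve)\in\cB$. Let $\psi=b^{-1}\psi_0$, a rapidly decaying vector of $\ell_2(\Z_N^d)$. By Lemma \ref{compare}, the part of (\ref{A6}) that we have kept is
\be\label{B6}
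\int\frac\nu\pi\,\big(\psi,X^*[A]\psi\big)\,dE+o(1).
\ee

Let $Z=(X-\bar X)^*[A]$, so that $\|Z\|_2^2\prec\del^4N^d$ by (\ref{E5}). The law of $|(\psi,Z\psi)|$ does not change when $\psi$ is translated, and the sum of its squares over all translates is at most $\|\psi\|_1^4\|Z\|_2^2$. Hence $\langle|(\psi,Z\psi)|^2\rangle\prec\del^4$, and we may replace $X$ by $\bar X$ in (\ref{B6}). On $\Sp$ we have $b\to1$, and the product of $\nu\,dE/\pi$ with the measure on $\Sp$ is $dp/(2\pi)^d$. So (\ref{B6}) equals
\be\label{C6}
\int(n\ve)^{-d}|\hat\varphi(p/n\ve)|^2\,\big[\sX_{u_*}(k')^*\mathsf F(\cdot/n\ve)\big](p)\,\frac{dp}{(2\pi)^d}+o(1).
\ee

Let $\mathcal P$ be the Markov operator with kernel proportional to $\int_0^1Q_t\,dt$. Multiply the numerator and denominator in (\ref{E4}) by $\eta_0/(\nu n^2\omega)$. With $\xi=p/n$ we obtain
\[
\sX_{u_*}(k')^*=s'\Big[s'-\frac{i\al\,k'\cdot\xi}{n\omega}+\frac{\pi|S^{d-1}||\xi|^{d+2}}{2d(2\pi)^d\al\omega}\Big(\int_0^1q_t\,dt\Big)(1-\mathcal P)\Big]^{-1}.
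\]
Here $\omega=\sqrt\al\,|\xi|(1+o(1))$. By (\ref{C1}) and Proposition \ref{model}(c), we have $\al\to a_{\rm hom}$, $\int Q_t\,dt\to Q$ and $\int q_t\,dt\to q>0$. The coefficient of $1-\mathcal P$ is therefore $\varkappa|\xi|^{d+1}(1+o(1))$. If $T=1$, the Feynman--Kac formula for $(\mathbf x_t,\mathbf p_t)$ shows that (\ref{C6}) has the asserted limit. If $T\to\infty$ then $u_*\to\infty$, and by Lemma \ref{diff} we may replace $\sX^*\mathbf 1$ by $1-\La$. This converges to $s/(s+\mathbf D(\xi/\ve)|k|^2)$, which again gives the asserted limit.

It remains to control the terms we discarded. When $\mathcal O=1$, the whole of (\ref{A6}) equals $1$, and the part we kept tends to $1$. Since $\|(1-\chi)f\|_2^2\le\|f\|_2^2-\|\chi f\|_2^2$, the contributions of $(1-\chi)f_\omega$ and of the remaining $\omega$ tend to zero. By the Schwarz inequality the same is true for general $\mathcal O$.
\end{proof}

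\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
We must show that $I_\ve(t)\to I(t)$ in probability for fixed $t$. The functions $I_\ve$ are uniformly bounded, and the exponentials span a dense subspace of $L^1(0,\infty)$. So Lemma \ref{abel} holds with $se^{-st}$ replaced by any integrable weight. Since $I$ is continuous, it is sufficient to prove that
\be\label{D6}
\lim_{s\to\infty}\limsup_{\ve\to0}\int_0^\infty se^{-st'}\big\langle\|B_{t'}U_t\psi_0\|_2^2\big\rangle\,dt'=0,\qquad B_{t'}=U_{t'}^*\mathcal OU_{t'}-\mathcal O .
\ee

Let $\vartheta\in C_c^\infty(\R^d\setminus\{0\})$ take values in $[0,1]$ and equal $1$ for $1/R\le|p|\le R$. We denote the multiplier $\vartheta(\xi/\ve)$ also by $\vartheta$, and write $\psi^\vartheta=\ve^{-d/2}\vartheta\del_0$ for the packet with $\hat\varphi=\vartheta$.

If the moduli of the entries of a random operator $V$ are stationary under translations, then $\langle\|V\del_0\|_2^2\rangle=\langle\|V^*\del_0\|_2^2\rangle$. Now $\psi_0$ is obtained from $\del_0$ by a multiplier of norm at most $C\ve^{-d/2}$. Taking adjoints twice, we therefore get
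\be\label{E6}
\big\langle\|B_{t'}\vartheta U_t\psi_0\|_2^2\big\rangle\le C\big\langle\|B_{t'}\psi^\vartheta\|_2^2\big\rangle .
\ee
The same argument shows that the frequencies $|\xi|<\ve/R$ of $U_t\psi_0$ carry expected mass at most $CR^{-d}$. The frequencies $|\xi|>R\ve$ carry mass at most $CR^{-2}$, because $(\psi_t,H\psi_t)$ is conserved. Hence $\langle\|(1-\vartheta)U_t\psi_0\|_2^2\rangle\le CR^{-2}$.

Finally we expand
\[
\|B_{t'}\psi^\vartheta\|_2^2=(U_{t'}\psi^\vartheta,\mathcal O^*\mathcal OU_{t'}\psi^\vartheta)+\|\mathcal O\psi^\vartheta\|_2^2-2\Re(U_{t'}\mathcal O\psi^\vartheta,\mathcal OU_{t'}\psi^\vartheta).
\]
Here $\mathcal O^*\mathcal O=|\mathsf F|^2$ and $\|\mathcal O\psi^\vartheta-\psi^{\mathsf F\vartheta}\|_2\to0$. By Lemma \ref{abel} and polarization, the integral of each of the three inner products against $se^{-st'}$ has a limit as $\ve\to0$. As $s\to\infty$ each limit tends to $\int|\mathsf F\vartheta|^2dp/(2\pi)^d$, so the three terms cancel. The left side of (\ref{D6}) is thus at most $CR^{-2}$, and we let $R\to\infty$.
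\end{proof}

\end{document}
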